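# Forward blow-ups of mean curvature flow and Ilmanen's self-expander conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ilmanen conjectured that the forward blow-ups of a mean curvature flow subconverge to self-expanders. We prove this at every point of every compact almost regular flow in $\mathbb R^3$. In all dimensions, we prove that *every* forward blow-up at a multiplicity-one asymptotically conical singularity is a self-expander, for every unit-regular continuation of the flow. We also show that the conjecture fails in $\mathbb R^4$ at a non-isolated singularity. The main tool is a forward monotonicity formula for Brakke flows of any codimension whose initial data are only approximately conical.

## 1. Introduction

By Huisken's monotonicity formula, a mean curvature flow enters a singularity self-similarly. In his 1995 lectures, Ilmanen [I2] conjectured that it also leaves self-similarly: for any flow, singular or not, and any spacetime point, the forward blow-ups converge subsequentially to self-expanders. The conjecture has a *weak form* (some forward blow-up is a self-expander) and a *strong form* (all of them are).

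The best previous results are the following.

* Bernstein–Wang [BW], building on the relative entropy of Deruelle–Schulze [DS], proved a forward monotonicity formula for hypersurfaces that start from an *exact* cone and are trapped between two self-expanders.
* Chodosh–Daniels-Holgate–Schulze [CDS] proved the strong form for the *innermost and outermost* flows from a hypersurface with an isolated conical singularity, in dimensions $2\le n\le6$. They use barriers, and point out serious obstacles to a forward monotonicity formula in that setting.
* At large times, convergence to self-expanders is known for entire graphs [EH] and for cones of small entropy [Gu].

A conical singularity can have many continuations besides the two extreme ones [HMW, JC]. Moreover, L. Chen [Ch] and Bernstein–Chen–Wang [BCW] constructed flows out of cones that are not self-similar. The question is whether such flows can occur as blow-ups.

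### Conventions

A *flow* is an integral $n$-dimensional Brakke flow $\mathcal M=(\mu_t)$ in $\mathbb R^N$ with $\mu_t(B_s(y))\le\Lambda s^n$ for all $t,s,y$. We require it to be *unit-regular*, that is, smooth in a spacetime neighborhood of each point of Gaussian density one. This class is compact [I1, SW].

Set
$$\mu^\tau_t(A)=e^{-n\tau/2}\mu_{e^\tau t}(e^{\tau/2}A),\qquad \mathcal M^\tau=(\mu_t^\tau)_{t>0},\qquad \nu_\tau=\mu_1^\tau .$$
A *forward blow-up* at $(0,0)$ is a limit of $\mathcal M^{\tau_i}$ with $\tau_i\to-\infty$. A *self-expander* is a flow for which $\nu_\tau$ is a fixed integral varifold, possibly zero, with $H=y^\perp/2$.

A *regular cone* $\mathcal C$ is the cone over a closed embedded submanifold of the sphere, possibly disconnected or empty. We write $\mu_{0+}=\lim_{t\downarrow0}\mu_t$. The flow *comes out of* $\mathcal C$ if $\mu_{0+}=\mathcal H^n\llcorner\mathcal C$.

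### Results

In $\mathbb R^3$ we use the *almost regular* flows of Bamler–Kleiner [BK]. They include all smooth flows, and all innermost and outermost flows, starting from closed embedded surfaces.

**Theorem A.** *Let $\mathcal M$ be a bounded almost regular flow in $\mathbb R^3$ starting from a closed embedded surface. Let $(0,0)$ be any spacetime point whose time is interior to the interval of definition.*

*(a) There is a set $S\subset(-\infty,0]$ with $|S\cap[-T,0]|/T\to1$ such that every forward blow-up taken along $S$ is a smooth embedded self-expander of multiplicity one, possibly empty.*

*(b) If all tangent flows at $(0,0)$ have the same asymptotic cone, this holds for every forward blow-up.*

The hypothesis of (b) holds if one tangent flow is compact [Sc], a cylinder [CM], or asymptotically conical [CS]. So it can fail only at a counterexample to Ilmanen's no-cylinder conjecture. By the recent preprint [OA], tangent flows at the first singular time are always unique, so (b) applies there too. We use [OA] for nothing else.

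**Theorem B.** *Let $\mathcal M$ be a flow of hypersurfaces in $\mathbb R^{n+1}$, defined for $|t|<t_1$. Suppose that one tangent flow at $(0,0)$ is a smooth asymptotically conical self-shrinker of multiplicity one. Then every forward blow-up at $(0,0)$ is a self-expander coming out of the asymptotic cone.*

There is no smallness assumption on the entropy and no restriction on the dimension. For $t>0$ the flow may be singular and have any topology.

**Theorem C.** *There is a flow of hypersurfaces in $\mathbb R^4$, smooth and properly embedded with multiplicity one for $t<0$, none of whose forward blow-ups at $(0,0)$ is a self-expander.*

This example is noncompact, and its singular set at time $0$ is a line.

Theorems A and B rest on an estimate valid in every codimension. For a submanifold $M$, put
$$\varepsilon_j=\sup\{|y^\perp|/|y| : y\in M,\ e^j\le|y|^2\le e^{j+1}\}.$$
These numbers vanish if $M$ is a cone. For a normal section $U$ of $\mathcal C$, write $r=|x|$ and $\|U\|_k=\sum_{i\le k}r^{i-1}|\nabla^iU|$.

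**Theorem D.** *Given a regular cone $\mathcal C$, $\Lambda<\infty$ and $p\in(0,1)$, there is $\eta_0>0$ with the following property. Let $j_0<j_1$ be integers. Suppose that in $\{\frac14e^{j_0/2}<|y|<4e^{j_1/2}\}$ the measure $\mu_{0+}$ is the area measure of the graph $M$ of a smooth section $U_0$ with $\|U_0\|_6\le\eta_0$. Then for every $R_*>0$,*
$$\int_{e^{j_0}}^{e^{j_1}}\!\!\int_{B_{R_*\sqrt t}}\Big|H-\frac{y^\perp}{2t}\Big|^2t^{-n/2}\,d\mu_t\,dt\le C\Big(1+\sum_{j_0\le j<j_1}\varepsilon_j^p\Big),$$
*where $C=C(\mathcal C,\Lambda,p,R_*)$ does not depend on $j_0,j_1$.*

**Corollary E.** *Let $\mathcal C$ be a regular cone and $p\in(0,1)$. Below, convergence to $\mathcal C$ means smooth, multiplicity-one convergence away from the origin.*

*(a) Suppose that $\mu_{0+}=\mathcal H^n\llcorner M$ near $0$, that $\lambda M\to\mathcal C$ as $\lambda\to\infty$, and that $\sum_{j\ll0}\varepsilon_j^p<\infty$. Then every forward blow-up is a self-expander.*

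*(b) Suppose that $\mu_{0+}=\mathcal H^n\llcorner M$ outside a compact set, that $\lambda M\to\mathcal C$ as $\lambda\to0$, and that $\sum_{j\gg0}\varepsilon_j^p<\infty$. Then every limit of $\mathcal M^{\tau_i}$ with $\tau_i\to+\infty$ is a self-expander.*

We do not claim that the limiting self-expander is independent of the sequence.

### Method

The rescaled flow $\nu_\tau$ is the gradient flow of $\int e^{|y|^2/4}$, which is infinite. For an exact cone one subtracts the energy of a self-expander with the same ends. For approximately conical data this fails, because the weight amplifies any deviation from the cone.

We compare the flow with a time average of itself instead, using a window that depends on the radius. This average is Gaussian-close to the flow, and its velocity is integrable in time. We then cut off at the radius where these two small quantities agree.

## 2. Preliminaries

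Put $\rho=e^{|y|^2/4}$, and let $W=H-y^\perp/2$ be the velocity of $\nu_\tau$. For compactly supported $\phi\ge0$ of class $C^1$, Brakke's inequality becomes
$$\Big[\int\phi\rho\,d\nu_\tau\Big]_{\tau_1}^{\tau_2}\le\int_{\tau_1}^{\tau_2}\!\!\int\big(-\phi|W|^2+W\cdot\nabla\phi+\partial_\tau\phi\big)\rho\,d\nu_\tau\,d\tau. \tag{2.1}$$
Taking $\phi$ to be the square of a cutoff gives
$$\int_\tau^{\tau+1}\!\!\int_{B_R}|W|^2\le C(R,\Lambda). \tag{2.2}$$
The left side in Theorem D equals $\int_{j_0}^{j_1}\int_{B_{R_*}}|W|^2d\nu_\tau\,d\tau$.

A normal graph $x+U(x,t)$ over $\mathcal C$ moves by mean curvature when
$$\partial_tU=a^{ij}(x,U,\nabla U)\nabla^2_{ij}U+f(x,U,\nabla U). \tag{2.3}$$
Here $a^{ij}$ is the inverse of the induced metric, so the principal part is scalar in every codimension. The equation is invariant under
$$U\mapsto U^\tau(x,t)=e^{-\tau/2}U(e^{\tau/2}x,e^\tau t).$$

We use pseudolocality in the following standard form. It follows from local regularity ([Wh], [INS, Theorem 1.5]) and Schauder estimates.

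**(P)** *Given $\eta>0$, there are $\eta_0,\kappa>0$, depending also on $\mathcal C$ and $\Lambda$, with the following property. Suppose that in $\{a/4<|y|<4b\}$ the measure $\mu_{0+}$ is a graph with $\|U_0\|_6\le\eta_0$. Then there is a solution $U$ of (2.3) on*
$$\Omega_{a,b}=\{a\le r\le b,\ 0\le t\le\kappa r^2\},$$
*with $U(\cdot,0)=U_0$ and $\|U\|_5\le\eta$, whose graph coincides with the flow in $\{2a\le|y|\le b,\ t\le\kappa|y|^2/4\}$.*

We write $u(x,\tau)=U^\tau(x,1)$ for the graph function of $\nu_\tau$.

**Lemma 1.** *Let $0<\beta<1/4$, and let $\eta,\kappa$ be small in terms of $\mathcal C$ and $\beta$. Let $w$ be the difference of two solutions of (2.3) on $\Omega_{a,b}$, each with $\|\cdot\|_5\le\eta$. Suppose that*

* *$|w|\le Ar$ on $\{t=\kappa r^2\}$, and*
* *$|w|\le B(1+r^2)$ on $\{t=0\}\cup\{r=a\}\cup\{r=b\}$.*

*Then for $\max(a,\kappa^{-1/2})+1\le r\le b-1$,*
$$\sum_{k\le3}|\nabla^kw|(x,1)\le C\big(Ae^{-\beta r^2}+Br^2\big),$$
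*with $C$ independent of $a,b,A,B$.*

*Proof.* The difference solves a linear system
$$\partial_tw=a^{ij}\nabla_{ij}^2w+O(r^{-1})\nabla w+O(r^{-2})w, \tag{2.4}$$
where $|a^{ij}-g_{\mathcal C}^{ij}|\le C\eta$. Choose $\beta_1>\beta$ and $s\in(1,2]$ with $\gamma=s\beta_1<1/4$. Where $w\ne0$, Kato's inequality gives
$$a^{ij}\nabla^2_{ij}|w|^s\ge s|w|^{s-2}\Big(\langle w,a^{ij}\nabla_{ij}^2w\rangle+(s-1)a^{ij}\langle\nabla_iw,\nabla_jw\rangle\Big).$$
The last term absorbs the first-order term in (2.4). Hence $P|w|^s\le0$ where $w\neq0$, with
$$P=\partial_t-a^{ij}\nabla_{ij}^2-C_sr^{-2}.$$

We use two kinds of barrier. For $\Phi=r^se^{-\gamma r^2/t}$,
$$\frac{P\Phi}\Phi\ge\gamma\big(1-4\gamma(1+C\eta)\big)\frac{r^2}{t^2}-\frac Ct-\frac C{r^2}.$$
This is positive on $\{0<t\le\kappa r^2\}$ when $\eta,\kappa$ are small. For $\Psi_l=r^le^{Kt/r^2}$ with $0\le l\le4$,
$$P\Psi_l\ge(K-C)r^{-2}\Psi_l\ge0\quad\text{on }\{|t|\le\kappa r^2\}, \tag{2.5}$$
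provided $K$ is large and $\kappa\le1/K$.

The maximum principle gives $|w|^s\le C(A^s\Phi+B^s\Psi_0+B^s\Psi_{2s})$. Thus
$$|w|\le C\big(Are^{-\beta_1r^2/t}+B(1+r^2)\big).$$
Interior Schauder estimates for (2.4) on $B_1(x)\times[\frac12,1]$ finish the proof. ∎

**Lemma 2.** *A flow out of a regular cone with $W=0$ for almost every $\tau$ is a self-expander.*

*Proof.* We must exclude loss of mass. By (2.1), $\nu_\tau$ is nonincreasing. By (P), outside a fixed ball it is a smooth graph with zero velocity. So for almost all $\tau_1<\tau_2$, the difference $\nu_{\tau_1}-\nu_{\tau_2}$ is a compactly supported rectifiable varifold $V$ with $H=y^\perp/2$. Testing its first variation with the vector field $y$ gives
$$n\|V\|(\mathbb R^N)=-\tfrac12\int|y^\perp|^2d\|V\|.$$
Hence $V=0$. Monotonicity handles the remaining times. ∎

## 3. The forward monotonicity formula

We prove Theorem D. By scaling, take $j_0=0$ and $j_1=m$. Fix $\delta\in(0,1/100]$ and $\beta=\frac14-\delta$ with $4\delta/\beta\le1-p$. Put
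$$h(r)=e^{-\beta r^2}.$$
Choose $\eta\le\sqrt\delta$, $\kappa$ and $\eta_0$ so that Lemma 1 and (P) apply, the latter with $a=1$ and $b=e^{m/2}$. Let $R_0\ge\kappa^{-1/2}+1$ be a large constant. All constants below are independent of $m$.

### Step 1. Comparing the flow with its own rescalings

Reset $\varepsilon_0=\varepsilon_m=1$, and define
$$\omega(\tau)=\sum_{j=0}^m\frac{\varepsilon_j}{\cosh((\tau-j)/2)},\qquad\sigma(\tau)=\int_0^\tau\omega .$$
Then
$$\omega\le C,\qquad|\omega'|\le\frac\omega2,\qquad\omega(\tau)\ge\max\big(e^{-|\tau|/2},e^{-|m-\tau|/2}\big),\qquad\int_{\mathbb R}\omega^p\le C\sum_j\varepsilon_j^p. \tag{3.1}$$
At $y=x+U_0(x)$ we have $y^\perp=(U_0-r\partial_rU_0)^\perp$. Therefore
$$|U_0-r\partial_rU_0|\le Cr\,\omega(2\log r). \tag{3.2}$$

Let $0\le\tau\le\tau'\le m$. Put $\theta=\min(1,\tau'-\tau)$ and $\ell=\sigma(\tau')-\sigma(\tau)$. We claim that for $R_0\le r\le e^{(m-\tau')/2}-1$,
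$$\sum_{k\le3}\big|\nabla^k\big(u(\cdot,\tau')-u(\cdot,\tau)\big)\big|\le C(\theta h+r^2\ell). \tag{3.3}$$

The solutions $U^\xi$ with $\tau\le\xi\le\tau'$ are all defined on $\Omega_{a,b}$, where now $a=e^{-\tau/2}$ and $b=e^{(m-\tau')/2}$. Since $|U^\xi|+|\partial_\xi U^\xi|\le Cr$, we have $|U^{\tau'}-U^\tau|\le C\theta r$ everywhere.

By (3.1), $\ell\ge c\,\theta\max(a,1/b)$. So on $r=a$ and $r=b$ the difference is at most $C\ell(1+r^2)$. At $t=0$, (3.2) and (3.1) bound it by
$$Cr\int_\tau^{\tau'}\omega(\xi+2\log r)\,d\xi\le Cr\max(r,r^{-1})\,\ell\le C\ell(1+r^2).$$
Lemma 1 now gives (3.3). Writing a dot for $\partial_\tau$ and letting $\tau'\to\tau$, we also get
$$|\dot u|\le C(h+r^2\omega). \tag{3.4}$$

### Step 2. A slowly moving reference surface

Let $\vartheta$ be a smooth probability density supported in $[-1,1]$, and put $k(r,s)=h(r)^{-1}\vartheta(s/h(r))$. On
$$\mathcal D=\{\tau\ge1,\ R_0\le r\le e^{(m-\tau-1)/2}-1\}$$
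define
$$v(x,\tau)=\int u(x,\tau')\,k\big(r,\sigma(\tau')-\sigma(\tau)\big)\,d\sigma(\tau'),\qquad w=u-v.$$

We check that (3.3) applies to every $\tau'$ in this integral. Put $\tau_r=m-2\log(r+1)$, so that $\tau_r\ge\tau+1$. By (3.1), $\sigma(\tau)\ge c$ and $\sigma(\tau_r)-\sigma(\tau)\ge c/(r+1)$. Both bounds exceed $h(r)$ when $R_0$ is large. Hence only $\tau'\in(0,\tau_r)$ contribute.

For these $\tau'$, (3.3) bounds $u(\cdot,\tau')-u(\cdot,\tau)$ and its derivatives by $Cr^2h$. Also
$$\int|\partial_r^ik|\,ds\le Cr^i,\qquad\int|\partial_r^i\partial_sk|\,ds\le Cr^i/h .$$
Since $\int k\,ds=1$ and $\int\partial_sk\,ds=0$, we have
$$w=-\int\big(u(\tau')-u(\tau)\big)\,k\,d\sigma(\tau'),\qquad \dot v=-\omega(\tau)\int\big(u(\tau')-u(\tau)\big)\,\partial_sk\,d\sigma(\tau').$$
Differentiating in $x$ gives
$$|w|+|\nabla w|+|\nabla^2w|\le Cr^4h,\qquad|\dot v|+|\nabla\dot v|\le Cr^3\omega(\tau). \tag{3.5}$$
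For large $R_0$ it follows that $\|v\|_2\le2\eta$.

### Step 3. The functional

Define $R(\tau)$ by $h(R(\tau))=c_0\,\omega(\tau)$, with $c_0$ so small that $R\ge10R_0$. By (3.1),
$$|(R^2)'|\le C,\qquad R^2\le C(1+m-\tau).$$
So there is a constant $m_0$ such that $\mathcal D$ contains $\{R_0\le r\le2R(\tau)\}$ whenever $1\le\tau\le m-m_0$. We consider only such $\tau$. If there are none, (2.2) proves the theorem.

Let $\zeta$ be a smooth nonincreasing function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put
$$\psi=\zeta(r^2-R(\tau)^2),\qquad\chi=\zeta(r^2-9R_0^2).$$
Call $\{R^2\le r^2\le R^2+1\}$ *the shell*. By the choice of $R$,
$$\omega\le Ch\ \text{ on }\operatorname{spt}\psi,\qquad h\le C\omega\ \text{ on the shell}. \tag{3.6}$$
Extend $\psi$ and $\chi$ to nonnegative test functions on $\mathbb R^N$. We take the extensions to equal $1$ on $B_{2R_0}$, to be supported in $B_{2R}$, and to be constant along the normal fibers of $\mathcal C$ near the graph.

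Write the $\rho$-weighted area of the graph of $u$ as $\int_{\mathcal C}L[u]$, where
$$L[u]=L(x,u,\nabla u),\qquad L(x,z,q)=e^{(r^2+|z|^2)/4}J(x,z,q),$$
and $J$ is the Jacobian. Let $E[u]=\operatorname{div}L_q[u]-L_z[u]$. For sections $\xi$, the first variation formula gives
$$E[u]\cdot\xi=L[u]\,W\cdot\xi,\qquad L_q[u](\nabla\psi\otimes\xi)=L[u]\,\xi\cdot\nabla^{\rm graph}\psi. \tag{3.7}$$
Along the flow, $W=\dot u^\perp$.

On $\{|z|\le2\eta r,\ |q|\le2\eta\}$, each derivative of $L$ is bounded by a power of $r$ times $e^{(1/4+\delta)r^2}$. Write $O^*(g)$ for a quantity bounded by $Cg\,e^{(1/4+2\delta)r^2}$. The extra $\delta$ absorbs all powers of $r$.

On $\operatorname{spt}\psi\cap\{r\ge R_0\}$, (3.4)–(3.7) give $E[u]=O^*(h)$, and hence $E[v]=O^*(h)$. Let $\phi$ be a smooth function compactly supported in that set. Taylor expansion about $v$ and integration by parts yield
$$\int_{\mathcal C}\phi\,(L[u]-L[v])+L_q[v](\nabla\phi\otimes w)=\int_{\mathcal C}\phi\,\big(-E[v]\cdot w+O^*(h^2)\big)=\int_{\mathcal C}\phi\,O^*(h^2). \tag{3.8}$$

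Define
$$\mathcal E(\tau)=\int\psi\rho\,d\nu_\tau-\int_{\mathcal C}(\psi-\chi)L[v]+\int_{\mathcal C}L_q[v](\nabla\psi\otimes w). \tag{3.9}$$

**Proposition 3 (forward monotonicity).** *We have $|\mathcal E|\le C$, and for $1\le\tau_1\le\tau_2\le m-m_0$,*
$$\mathcal E(\tau_2)-\mathcal E(\tau_1)\le-\int_{\tau_1}^{\tau_2}\!\!\int_{B_{R(\tau)}}|W|^2\rho\,d\nu_\tau\,d\tau+C\int_{\tau_1}^{\tau_2}\omega^p\,d\tau.$$

*Proof.* Apply (3.8) with $\phi=\psi-\chi$:
$$\mathcal E=\int\chi\rho\,d\nu_\tau+\int_{\mathcal C}L_q[v](\nabla\chi\otimes w)+\int_{\mathcal C}(\psi-\chi)O^*(h^2).$$
The first two terms are integrals over a fixed compact set, and are bounded. The third is bounded because $|O^*(h^2)|\le Ce^{(-1/4+4\delta)r^2}$.

Since $\psi$ is constant along the fibers, $\dot u\cdot\nabla\psi=0$. Thus $W\cdot\nabla\psi=-\dot u\cdot\nabla^{\rm graph}\psi$. By (2.1) and (3.7), the following holds in the integrated sense:
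$$\frac d{d\tau}\int\psi\rho\,d\nu_\tau\le-\int\psi|W|^2\rho\,d\nu_\tau+\int_{\mathcal C}\dot\psi L[u]-L_q[u](\nabla\psi\otimes\dot u).$$
For the reference surface,
$$\frac d{d\tau}\int_{\mathcal C}(\psi-\chi)L[v]=\int_{\mathcal C}\dot\psi L[v]-(\psi-\chi)E[v]\cdot\dot v-L_q[v](\nabla(\psi-\chi)\otimes\dot v).$$
Differentiate the last term of (3.9) as well, and use $\dot u=\dot v+\dot w$. We obtain $\dot{\mathcal E}\le-\int\psi|W|^2\rho\,d\nu_\tau+I_1+\dots+I_5$, where
$$\begin{aligned}
I_1&=\int\dot\psi\,(L[u]-L[v])+L_q[v](\nabla\dot\psi\otimes w),\\
I_2&=-\int(L_q[u]-L_q[v])(\nabla\psi\otimes\dot u),\\
I_3&=\int(\partial_\tau L_q[v])(\nabla\psi\otimes w),\\
I_4&=\int(\psi-\chi)E[v]\cdot\dot v,\\
I_5&=-\int L_q[v](\nabla\chi\otimes\dot v).
\end{aligned}$$

By (3.8), $I_1$ is an integral of $O^*(h^2)$ over the shell. So is $I_2$, by (3.4)–(3.6). On the shell, $h^2\le Ch\omega$. By (3.5), the integrands of $I_3$ and $I_4$ are $O^*(h\omega)$, and $|I_5|\le C\omega$. Therefore
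$$\sum_i|I_i|\le C\omega+C\omega\int_{\mathcal C\cap\{r^2\le R^2+1\}}e^{3\delta r^2}\le C\omega\,e^{4\delta R^2}\le C\omega^{1-4\delta/\beta}\le C\omega^p.\qquad∎$$

### Step 4. Conclusion

*Proof of Theorem D.* Suppose that $R(\tau)<R_*$ somewhere on $[j,j+1]$. Then $\omega\ge c(R_*)$ on that whole interval, so there are at most $C\int\omega^p$ such intervals. On these intervals, and on $[0,1]\cup[m-m_0,m]$, use (2.2). On the rest, use Proposition 3 and (3.1). ∎

*Proof of Corollary E.* Let $j_0\to-\infty$ in case (a) and $j_1\to\infty$ in case (b). For each $R_*$, the function $\tau\mapsto\int_{B_{R_*}}|W|^2d\nu_\tau$ is then integrable near $-\infty$, respectively $+\infty$. So along $\mathcal M^{\tau_i}$, the integral of $|W|^2$ over any compact spacetime set tends to zero.

By Fatou's lemma and varifold compactness, any limit has $W=0$ for almost every $\tau$. It comes out of $\mathcal C$, by (P), the bound $|\partial_tU|\le C/r$, and the area bound near the origin. Apply Lemma 2. ∎

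## 4. Proof of Theorem B

Let $\Sigma$ be the shrinker and $\mathcal C$ its cone. Let $F(\xi)$ be the Gaussian area of the backward rescaled flow at $\xi=-\log(-t)$. We use three results of Chodosh–Schulze [CS, Theorem 1.1, Corollary 1.2, and the rate of convergence in §9].

1. The tangent flow is unique.
2. Near $0$ the flow is smooth for small $t<0$. As $t\uparrow0$ it converges smoothly away from $0$ to a hypersurface $M$, and $\lambda M\to\mathcal C$ as $\lambda\to\infty$.
3. By their Łojasiewicz inequality, $F(\xi)-F(\infty)\le C\xi^{-1-\alpha}$ for some $\alpha>0$.

By unit-regularity, $\mu_{0+}=\mathcal H^n\llcorner M$ near $0$. By Corollary E(a), it suffices to show that $\sum_{j\gg0}\varepsilon_{-j}^p<\infty$ for some $p<1$.

Put $D_i=F(i-1)-F(i+2)$ for large $i$. Then $\sum_{i\ge j}D_i\le Cj^{-1-\alpha}$. Hölder's inequality gives
$$\sum_{2^k\le i<2^{k+1}}D_i^{p/2}\le C\,2^{k(1-p(2+\alpha)/2)}.$$
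Fix $p\in(\frac2{2+\alpha},1)$. Then $\sum_iD_i^{p/2}<\infty$.

By uniqueness of the tangent flow and local regularity, the flow is a graph $U$ over $\mathcal C$ with $\|U\|_5\le\eta$ on $\{0<r\le2r_0,\ -2\kappa r^2\le t\le0\}$, for small $\kappa$ and $r_0$. Put
$$Z=U-r\partial_rU-2t\partial_tU.$$
By scale invariance, $Z$ solves the linearization of (2.3), which has the form (2.4). So $P|Z|^2\le0$, where $P$ is as in Lemma 1 with $s=2$.

The component of $Z$ normal to the graph is $y^\perp-2tH$, and its length is comparable to $|Z|$. Huisken's formula bounds this quantity in $L^2$. The local $L^2$–$L^\infty$ estimate for (2.4) therefore gives
$$|Z|^2\le Cr^2D_i\qquad\text{where } t=-\kappa r^2\in[-e^{-i},-e^{-i-1}].$$
On $r=r_0$ we have $|Z|\le C$.

Fix a large $j$, and put $A_j=e^{-j}+\sum_ie^{-|i-j|}D_i$. By (2.5), the function
$$CA_j\big(e^{-j}\Psi_0+e^j\Psi_4\big)$$
is a supersolution. Where $r^2$ is comparable to $e^{-i}$, it is comparable to $Cr^2A_je^{|i-j|}$. So for large $C$, independent of $j$, it dominates $|Z|^2$ on the parabolic boundary of $\{r\le r_0,\ -\kappa r^2\le t<0\}$.

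Apply the maximum principle on $\{t\le-\epsilon\}$ and let $\epsilon\to0$. Evaluating at $t=0$, with $r^2$ comparable to $e^{-j}$, gives $\varepsilon_{-j}^2\le CA_j$. Hence
$$\sum_j\varepsilon_{-j}^p\le C\Big(1+\sum_iD_i^{p/2}\Big)<\infty.\qquad∎$$

## 5. Proof of Theorem A

Identify a flow on $t>0$ with the measure $d\nu_\tau\,d\tau$, extended by zero after its final time. The closure of $\{\mathcal M^\tau:\tau\le0\}$ in the weak topology is compact and metrizable, and rescaling acts continuously by translation in $\tau$.

Let $\mathcal L$ be the set of forward blow-ups. It is compact and invariant under rescaling. Let $\mathcal S\subset\mathcal L$ be the closed subset of self-expanders.

We use two results of Bamler–Kleiner [BK, Theorems 1.2, 1.7 and 1.10]. The second extends work of L. Wang [Wa].

* Every blow-up limit of $\mathcal M$ is almost regular. In particular, at almost every time it is a smooth embedded surface of multiplicity one.
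* Every tangent flow has finitely many ends, each smoothly conical or cylindrical. Their links, which are curves or points, are pairwise disjoint.

The first result shows that every element of $\mathcal S$ is smooth and embedded with multiplicity one.

Each $\mathcal N\in\mathcal L$ is the positive-time part of a blow-up limit whose negative-time part is a tangent flow. By the second result, the conical ends of this tangent flow define a regular cone $\mathcal C$, its *asymptotic cone*. As $t\uparrow0$ the measures tend to $\mathcal H^2\llcorner\mathcal C$, since the area bound excludes mass on rays. The density at $(x,0)$ is one for $x\in\mathcal C\setminus\{0\}$. By unit-regularity, $\mathcal N$ comes out of $\mathcal C$.

### Part (a)

Let $d$ be the distance to $\mathcal S$. Apply Corollary E(a) to $\mathcal N\in\mathcal L$, for which all $\varepsilon_j$ vanish. It shows that $\mathcal S\neq\emptyset$ and that $d(\mathcal N^\tau)\to0$ as $\tau\to-\infty$.

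By dominated convergence, $d$ has integral zero against every invariant probability measure on $\mathcal L$. Every weak limit of $T^{-1}\int_{-T}^0\delta_{\mathcal M^\tau}\,d\tau$ as $T\to\infty$ is such a measure. Hence
$$\frac1T\int_{-T}^0d(\mathcal M^\tau)\,d\tau\to0.$$
It follows that $d(\mathcal M^\tau)\to0$ along a set of density one. ∎

### Part (b)

Now all elements of $\mathcal L$ come out of one cone $\mathcal C$. If $\mathcal C$ is empty, they all vanish, so assume it is not. We have no rate of convergence to $\mathcal C$, and use Sard's theorem in its place.

**Step 1. A Lyapunov function on $\mathcal L$.** Take $\delta=1/100$ in the notation of Section 3. Apply Lemma 1 with $B=2\eta\max(a,1/b)$, and let $a\to0$ and $b\to\infty$. For the graph functions $u_1,u_2$ of any two time slices of members of $\mathcal L$, we get
$$\sum_{k\le3}|\nabla^k(u_1-u_2)|+|\dot u_1|\le Ch\qquad(r\ge R_0). \tag{5.1}$$

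Let $v$ be one fixed such graph function. Define $\mathcal E_R$ by (3.9), with this $v$ and a constant radius $R$. By (5.1), identity (3.8) holds on all of $\{r\ge R_0\}$.

Applied to the difference of two cutoffs, (3.8) shows that $\mathcal E_R$ converges as $R\to\infty$, uniformly in $\tau$ and in the flow, to a bounded function $\mathcal E_\infty$. In the proof of Proposition 3 only $I_2$ remains, and it tends to zero. Thus
$$\mathcal E_\infty(\tau_2)-\mathcal E_\infty(\tau_1)\le-\int_{\tau_1}^{\tau_2}\!\!\int|W|^2\rho\,d\nu_\tau\,d\tau .$$

Put $G(\mathcal N)=\pi^{-1/2}\int\mathcal E_\infty(\tau)e^{-\tau^2}d\tau$. This is a uniform limit of continuous functions on $\mathcal L$, so it is continuous. By Lemma 2,
$$\tau\mapsto G(\mathcal N^\tau)\ \text{ is strictly decreasing unless }\mathcal N\in\mathcal S. \tag{5.2}$$

**Step 2. The set $G(\mathcal S)$ has measure zero.** By compactness it suffices to work near one $\Sigma_0\in\mathcal S$. Let $u_0$ be the graph function of its ends. Choose a unit field $\mathbf n$ transverse to $\Sigma_0$ that equals a unit normal of $\mathcal C$ for large $r$. Write
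$$\Sigma_\varphi=\{y+\varphi(y)\mathbf n(y):y\in\Sigma_0\}.$$

Extend $r$ to a smooth positive function on $\Sigma_0$. Let $\tilde g$ be a metric equal to $r^2g_{\mathcal C}$ on the ends. It has bounded geometry. Set
$$X=e^{-r^2/6}C^{2,1/2}(\Sigma_0,\tilde g),\qquad Y=r^2e^{-r^2/6}C^{0,1/2}(\Sigma_0,\tilde g).$$
By Allard's theorem and (5.1), the elements of $\mathcal S$ near $\Sigma_0$ have the form $\Sigma_\varphi$ with $\varphi$ small in $X$. Here we use $\beta>1/6$.

Define the scalar function $Q(\varphi)$ by $W_{\Sigma_\varphi}=Q(\varphi)\,\mathbf n^\perp$. On the ends, identifying sections with functions and writing $u=u_0+\varphi$,
$$Q(\varphi)=a^{ij}\nabla^2_{ij}u+f(x,u,\nabla u)+\tfrac12(r\partial_ru-u).$$
Thus $Q:X\to Y$ is smooth near $0$, with $Q(0)=0$.

The operator $r^{-2}e^{r^2/6}\,DQ(0)\,e^{-r^2/6}$ is uniformly elliptic for $\tilde g$ and has bounded Hölder coefficients. Near infinity its zeroth-order coefficient is
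$$\tfrac19a^{ij}\nabla_ir\nabla_jr-\tfrac16+O(r^{-2}),$$
which is at most a negative constant for small $\eta$. Subtracting a compactly supported potential makes this true everywhere. The resulting operator is invertible, by the maximum principle and Schauder theory. The potential is a compact operator, so $DQ(0)$ is Fredholm.

Let $\Pi$ be a projection onto the range of $DQ(0)$. Near $0$, the set $\mathcal Z=\{\Pi Q=0\}$ is a smooth finite-dimensional manifold containing all zeros of $Q$.

Let $\mathfrak a(\varphi)$ be the weighted area density of $\Sigma_\varphi$. Put
$$\mathcal A(\varphi)=\int_{\Sigma_0}\big(\mathfrak a(\varphi)-\mathfrak a(0)-D\mathfrak a(0)\varphi\big).$$
The integrand is a quadratic form in $(\varphi,\nabla\varphi)$. Its coefficients depend smoothly on $(\varphi,\nabla\varphi)$, with all derivatives $O^*(1)$. Since $\frac13>\frac14+2\delta$, the function $\mathcal A$ is smooth near $0\in X$.

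If $Q(\varphi)=0$, then $D\mathcal A(\varphi)$ vanishes on compactly supported functions. By dominated convergence it vanishes on all of $X$.

Finally, let $\Sigma_\varphi\in\mathcal S$. Stationarity of $\Sigma_0$ gives $\int D\mathfrak a(0)(\psi\varphi)=0$. Hence
$$\mathcal E_R(\Sigma_\varphi)-\mathcal E_R(\Sigma_0)=\int\psi\big(\mathfrak a(\varphi)-\mathfrak a(0)-D\mathfrak a(0)\varphi\big)+\int(L_q[v]-L_q[u_0])(\nabla\psi\otimes\varphi\mathbf n).$$
The last term tends to zero by (5.1), so $G(\Sigma_\varphi)-G(\Sigma_0)=\mathcal A(\varphi)$. This number is a critical value of $\mathcal A|_{\mathcal Z}$. Sard's theorem completes Step 2.

**Step 3. $\mathcal L=\mathcal S$.** This step is a standard argument in dynamical systems; compare [Be]. Extend $G$ continuously to the orbit closure, and put $g(\tau)=G(\mathcal M^\tau)$.

Suppose $\mathcal L\ne\mathcal S$. By (5.2) and Step 2, there is $c\notin G(\mathcal S)$ with
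$$\liminf_{\tau\to-\infty}g<c<\limsup_{\tau\to-\infty}g.$$
We claim that for some $\tau_1$, the conditions $\tau\le\tau_1$ and $g(\tau)\le c$ imply $g<c$ on $[\tau+1,\tau+2]$. Otherwise a limit gives $\mathcal N\in\mathcal L$ and $s\in[1,2]$ with $G(\mathcal N)\le c\le G(\mathcal N^s)$. By (5.2), this forces $c\in G(\mathcal S)$.

Iterating the claim, $g(\tau)\le c$ implies $g<c$ on $[\tau+1,\tau_1]$. There are arbitrarily negative such $\tau$, so $\limsup g\le c$. This is a contradiction. ∎

**Corollary.** *An asymptotically conical singularity of a flow as in Theorem A is an isolated point of the spacetime singular set.*

*Proof.* For $t\le0$ this is [CS, Corollary 1.2]. By (P), singular points $(y_i,t_i)\to(0,0)$ with $t_i>0$ would satisfy $|y_i|\le C\sqrt{t_i}$. Rescale by $\sqrt{t_i}$. Every limit is smooth with multiplicity one by Theorem A(b), which contradicts local regularity. ∎

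## 6. Proof of Theorem C

We resolve a line of conical singularities in two different ways on alternate dyadic intervals. Related "slit" examples are discussed in [I2]. Write points of $\mathbb R^4$ as $(x,z)$, with $x=(x',x_3)\in\mathbb R^3$.

### Ingredients

* For small $\eta_2>0$, there is a rotationally symmetric self-expanding annulus asymptotic to $\{|x_3|=\eta_2|x'|\}$ [ACI, He]. Let $D_2$ be the closed region that it bounds and that contains the $x_3$-axis.
* By Ketover [Ke, Theorem 1.1], there is an embedded asymptotically conical shrinker $\Sigma\subset\mathbb R^3$ whose cone $\mathcal C$ consists of two graphical sheets. They are mirror images across $\{x_3=0\}$, and can be taken as close to that plane as we wish. We may thus assume that $\mathcal C\setminus\{0\}\subset\{\eta_1|x'|<|x_3|<\eta_2|x'|\}$ for some $\eta_1>0$. Let $K$ be the region between the sheets.
* Let $D_1$ be the closed region between the self-expanding entire graph asymptotic to $\{x_3=\eta_1|x'|\}$ [EH] and its mirror image. Its interior contains $\{x_3=0\}$.

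Fix $R$ so that $D_1\setminus B_{R-1}\subset K$ and $D_2\setminus B_{R-1}\subset\mathbb R^3\setminus K$, with both sets at distance at least $4$ from $\mathcal C$.

For $k\ge1$, put $z_k=2^{-k}$ and $I_k=[\frac34z_k,\frac54z_k]$. These intervals are disjoint. Let $D^k=D_1$ for odd $k$ and $D^k=D_2$ for even $k$.

### The flow

Let $t_i=16^{-i}$. Form a set $K_i$ from $K\times\mathbb R$ as follows. For each $k\le i$, add the solid cylinder $B_{R\sqrt{t_i}}\times I_k$ if $k$ is odd, and remove it if $k$ is even. Then intersect with the ball of radius $i$ in $\mathbb R^4$. The boundaries $\partial K_i$ have uniformly bounded area ratios.

Elliptic regularization [I1, Wh] gives a flow $\mathcal M_i$ starting from $\partial K_i$ at time $t_i$. Let $Z_i$ be its spacetime support. It carries an integral current with boundary $\partial K_i\times\{t_i\}$. So no path in $\{t\ge t_i\}\setminus Z_i$ joins the interior of $K_i$ at time $t_i$ to its exterior at time $t_i$.

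The area bounds persist by Huisken's formula, so a subsequence converges to a flow on $t>0$. Its measures tend to $\mathcal H^3\llcorner(\mathcal C\times\mathbb R)$ as $t\downarrow0$. This follows from pseudolocality off the $z$-axis and from the area bound near it. Joining this flow to $\sqrt{-t}\,\Sigma\times\mathbb R$ for $t<0$ gives a flow $\mathcal M$.

Below we use that spacetime supports converge when flows converge. This is a consequence of the monotonicity formula.

### The two choices persist

Comparison with shrinking spheres shows that $Z_i(t)$ lies within $3\sqrt{t-t_i}$ of $\partial K_i$. Hence for large $i$, $|z|\le1$ and $t_i\le t\le1$,
$$(\sqrt t\,x,z,t)\notin Z_i\quad\text{if } R+3<|x|<R+6\ \text{ and }\ \operatorname{dist}(x,D_1\cup D_2)<1. \tag{6.1}$$
For $L\ge1$, define
$$T_k=\big\{(\sqrt t\,x,z,t):\ t>0,\ x\in D^k\cap\bar B_{R+5},\ |z-z_k|\le z_k/4-L\sqrt t\big\}.$$

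**Claim.** *There is $L$ such that $Z_i\cap T_k=\emptyset$ for all large $i$ and all $k\le i$.*

*Proof.* At time $t_i$, the set $T_k$ has distance at least $\sqrt{t_i}$ from $\partial K_i$. By the sphere comparison, there is $\theta=\theta(R)<1$ such that no contact occurs before time $t_i/\theta$.

Suppose the claim fails for a sequence $L\to\infty$. For each $L$, take an earliest contact point. Translate it to $z=0$, and rescale parabolically so that its time is $1$. Pass to a subsequence along which $D^k=D$ is fixed and the flows converge on $(\theta,\infty)$. Let $Z$ be the support of the limit.

By (6.1), $Z$ contains a point $(x_*,0,1)$ with $x_*\in D$ and $|x_*|\le R+3$. For $t<1$, the rescaled $T_k$ includes the range $|z|\le L(1-\sqrt t)$. Hence for $\theta<t<1$, the set $Z(t)$ misses the interior of $\sqrt t\,(D\cap B_{R+5})\times\mathbb R$.

It follows that $x_*\in\partial D$, and that $Z$ touches the smooth flow $\sqrt t\,\partial D\times\mathbb R$ from one side. The support of a Brakke flow is a weak set flow [I1]. So near any touching point, the least height of $Z$ over the smooth flow is a nonnegative viscosity supersolution of a quasilinear parabolic equation that has $0$ as a solution.

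By the strong maximum principle [DL], $Z(1)$ contains the whole component of $(\partial D\cap B_{R+5})\times\mathbb R$ through $(x_*,0)$. Since $\partial D$ has no compact component, this component reaches $|x|>R+3$. That contradicts (6.1). ∎

### No blow-up is self-similar

Consider the segments
$$S(z,t)=\{(s\sqrt t\,e_1,z,t):0\le s\le R+4\},$$
and let $0<\sqrt t\le z_k/(8L)$.

If $k$ is odd, $S(z_k,t)$ lies in the interior of $T_k$. By the claim, the support of $\mathcal M$ misses this open set.

If $k$ is even and $i$ is large, the endpoint $s=0$ is joined within $T_k$ to a point at time $t_i$ in the exterior of $K_i$. The other endpoint is joined to an interior point of $K_i$ by the path
$$t'\mapsto\big((R+4)\sqrt{t'}\,e_1,z_k,t'\big),\qquad t_i\le t'\le t,$$
which misses $Z_i$ by (6.1). So $S(z_k,t)$ meets $Z_i$. It therefore meets the support of $\mathcal M$.

The families of segments and of sets $T_k$ are preserved by parabolic dilation by $4$, which shifts $k$ by two. Given a sequence of dilation factors tending to infinity, pass to a subsequence that converges modulo powers of $4$ to some $a\in[1,4]$.

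For every $k\in\mathbb Z$ and $0<\sqrt t\le a2^{-k}/(8L)$, the support of the resulting blow-up misses $S(a2^{-k},t)$ if $k$ is odd and meets it if $k$ is even. It is therefore not invariant under $(y,t)\mapsto(y/2,t/4)$, and the blow-up is not a self-expander. ∎
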